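\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\OM}{\Omega}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\pd}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness for ideal flow with signed vorticity]{A short proof of uniqueness for planar ideal flow with signed vorticity on singular domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

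\begin{abstract}
Lacave proved that the two dimensional Euler equations have a unique weak solution inside or outside a simply connected set with corners of angle greater than $\pi/2$, when the initial vorticity is bounded, compactly supported and of one sign (with a sign condition on the circulation in the exterior case). We give a short proof, in which the analysis near the corners is replaced by one identity for the Green function and Jensen's inequality. The proof uses no regularity of the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The velocity $u$ and the pressure $p$ of an ideal incompressible fluid filling a domain $\OM\subset\R^2$ obey the Euler equations
\begin{equation}\label{euler}
\pd_t u+u\cdot\na u+\na p=0,\qquad \diver u=0,\qquad u\cdot\hat n|_{\pd\OM}=0,\qquad u|_{t=0}=u_0 ,
\end{equation}
and the vorticity $\om=\curl u=\pd_1u_2-\pd_2u_1$ is transported:
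\begin{equation}\label{transport}
\pd_t\om+\diver(u\om)=0 .
\end{equation}

In smooth domains, solutions with bounded vorticity are unique by the theorem of Yudovich \cite{Y}. His argument needs $\na u\in L^p$ for all large $p$, which fails at a corner of angle greater than $\pi/2$. For general bounded vorticity, uniqueness has been extended to acute corners \cite{LMW,DT} and to some domains rougher than $C^{1,1}$ \cite{AN}.

Lacave \cite{L} treated large angles by showing that a vorticity of one sign stays away from the boundary. Following an idea of Marchioro \cite{M}, he used the stream function as a Liapounov function. A simpler Liapounov function works without the sign condition when there are no reentrant corners \cite{LZ,HZ1}, but vorticity of both signs can reach a reentrant corner in finite time \cite{LZ}. The work closest to ours is that of Han and Zlato\v s \cite{HZ2}. They sharpened Lacave's estimates and proved uniqueness among non-negative solutions in bounded Lipschitz domains whose tangent angle is Dini continuous up to summable jumps. Both \cite{L} and \cite{HZ2} first determine the boundary behavior of the derivative of the Riemann map, and then estimate singular integrals weighted by it.

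\emph{The purpose of this note is to prove Lacave's theorems without any information on the boundary behavior of that derivative.}

\medskip

Throughout, $\OM$ is either a bounded simply connected domain or an \emph{exterior domain}. By the latter we mean a connected set $\R^2\setminus\Cc$, where $\Cc$ is compact, connected and contains more than one point. A field $v\in L^2_{\rm loc}(\overline\OM)$ is called \emph{admissible} if $\curl v\in L^1\cap L^\infty(\OM)$, if
\begin{equation}\label{tangent}
\int_\OM v\cdot\na q=0\quad\text{for all $q\in H^1_{\rm loc}(\OM)$ with bounded support and $\na q\in L^2(\OM)$},
\end{equation}
and, in the exterior case, if $v(x)\to0$ as $|x|\to\infty$. By interior elliptic regularity, such a field belongs to $W^{1,p}_{\rm loc}(\OM)$ for all $p<\infty$. A \emph{global weak solution} of \eqref{euler} is a field
\[
u\in L^\infty_{\rm loc}([0,\infty);L^2_{\rm loc}(\overline\OM)),\qquad \curl u\in L^\infty(\R^+;L^1\cap L^\infty(\OM)),
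\]
which is admissible at almost every time and satisfies
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\OM\big(u\cdot\pd_t\f+(u\otimes u):\na\f\big)=-\int_\OM u_0\cdot\f(0,\cdot)
\end{equation}
for all divergence free $\f\in C_c^\infty([0,\infty)\times\OM)$. This is the notion used in \cite{L}; Subsection \ref{sect:class} comments on two differences in wording.

\begin{theorem}\label{main1}
Let $\OM$ be a bounded simply connected domain, and let $u_0$ be admissible with $\om_0=\curl u_0$ compactly supported in $\OM$. If $\om_0\ge0$, or if $\om_0\le0$, then \eqref{euler} has exactly one global weak solution.
\end{theorem}

In an exterior domain, let $\gamma_0$ be the circulation of $u_0$ around $\Cc$, computed counterclockwise on a curve which encloses $\Cc$ and no point of $\supp\om_0$.

\begin{theorem}\label{main2}
Let $\OM$ be an exterior domain, and let $u_0$ be admissible with $\om_0=\curl u_0$ compactly supported in $\OM$. If $\om_0\ge0$ and $\gamma_0\le-\int\om_0$, or if $\om_0\le0$ and $\gamma_0\ge-\int\om_0$, then \eqref{euler} has exactly one global weak solution.
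\end{theorem}

These are Theorems 1.2 and 1.3 of \cite{L}, with the hypotheses on $\pd\OM$ removed. The existence part is due to G\'erard-Varet and Lacave \cite{GL1,GL2}, so the issue is uniqueness. A reflection of the plane exchanges the two sign conditions, and we only treat the first.

\medskip

Here is the idea. The stream function is the Green potential $\psi(x)=\int G(x,y)\,d\mu(y)$ of a positive measure $\mu$, of mass $m$. Writing $G_x=G(x,\cdot)$, we have
\[
\int_\OM|\na^\perp G_y\cdot\na G_x|=\Lambda\big(G(x,y)\big),
\]
where $\Lambda$ is an explicit concave function, the same for all domains, and $\Lambda(a)\le2a\ln(1/a)$ for small $a$. Since $\pd_t\psi(x)=\int\om\,u\cdot\na G_x$, Jensen's inequality gives
\[
|\pd_t\psi|\le\|\om\|_{L^\infty}\,m\,\Lambda(\psi/m).
\]
As $u\cdot\na\psi=0$, this prevents the vorticity from reaching the boundary, where $\psi=0$.

The general plan, the Liapounov function and its use as a test function come from \cite{L}. Comparing $\pd_t\psi$ and $\psi$ through their integral kernels has a precedent in \cite[Lemmas 2.4 and 2.5]{HZ2}, and integrating a Jacobian along the level lines of a Green function is familiar from Wente's inequality \cite{T}. What we believe to be new is the identity above and its combination with Jensen's inequality. Besides textbook facts on conformal maps and the Laplacian, the proof uses only the Calder\'on--Zygmund inequality in $\R^2$ and the interior renormalization property of DiPerna and Lions.

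\medskip

Section \ref{sect:green} contains the identity and the conservation laws. The estimate of $\pd_t\psi$ is proved in Section \ref{sect:liap} and used in Section \ref{sect:support} to confine the vorticity. Section \ref{sect:unique} concludes with a localized form of Yudovich's energy estimate. For completeness, Section \ref{sect:tech} proves two known facts in our setting, the Biot--Savart law and existence. Section \ref{sect:final} gathers some comments.

\medskip

We write $\na^\perp=(-\pd_2,\pd_1)$ and $d(x)=\operatorname{dist}(x,\pd\OM)$. We fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set $\chi_R(x)=\chi(|x|/R)$.

\section{Green function and Biot--Savart law}\label{sect:green}

\subsection{Conformal mapping}

Let $\hO=\OM$ in the bounded case and $\hO=\OM\cup\{\infty\}$ in the exterior case. In both cases, the Riemann mapping theorem provides a biholomorphism $\Tc$ from $\hO$ onto the unit disk. The Green function
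\begin{equation}\label{green}
G(x,y)=G_y(x)=\frac1{2\pi}\ln\left|\frac{1-\Tc(x)\overline{\Tc(y)}}{\Tc(x)-\Tc(y)}\right|,\qquad x,y\in\hO,
\end{equation}
is positive, symmetric and independent of the choice of $\Tc$. For a measure $\mu$ on $\hO$ we put $G[\mu](x)=\int G(x,y)\,d\mu(y)$, and we identify a function $f$ with the measure $f\,dy$.

\begin{lemma}\label{basic}
For $x\in\OM$ and $y\in\hO$, with the convention $1/|x-\infty|=0$,
\begin{align}
|\na G_y(x)|&\le\frac1{d(x)}+\frac1{|x-y|},\label{koebe}\\
G(x,y)&\le C_R\Big(1+\ln^+\frac1{|x-y|}\Big)\quad\text{if }|x|\le R.\label{log}
\end{align}
Moreover $G[f](x)\to0$ as $d(x)\to0$, uniformly for $f$ in bounded subsets of $L^1\cap L^\infty(\OM)$.
\end{lemma}

\begin{proof}
Choose $\Tc$ with $\Tc(y)=0$, so that $|\na G_y|=|\Tc'|/(2\pi|\Tc|)$. Let $r=\min(d(x),|x-y|)$. As $\Tc$ is injective and does not vanish on $B(x,r)$, Koebe's one-quarter theorem gives $|\Tc(x)|\ge r|\Tc'(x)|/4$. This proves \eqref{koebe}.

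For \eqref{log} we may assume $\pd\OM\subset B(0,R)$. The maximum principle in $y$ gives
\[
G(x,y)\le\frac1{2\pi}\ln\frac{2R}{|x-y|}+G_\infty(y).
\]
The last term is absent in the bounded case, and is $\frac1{2\pi}\ln(1+|y|)+O(1)$ in the exterior case. Hence \eqref{log} holds.

Finally, for $\e>0$,
\[
|G[f](x)|\le\e\|f\|_{L^1}+\Big(\int_\OM G_x^2|f|\Big)^{1/2}\|f\|_{L^\infty}^{1/2}\,\big|\{G_x>\e\}\big|^{1/2}.
\]
As $d(x)\to0$, the integral stays bounded by \eqref{log}. Also $|\Tc(x)|\to1$, so $G_x\to0$ uniformly on compact subsets of $\hO$, and therefore $|\{G_x>\e\}|\to0$.
\end{proof}

In particular, if $f\in L^1\cap L^\infty$, then $G[f]\in C^1(\OM)$ and we may differentiate under the integral sign. If in addition $f$ has bounded support, then $G[f]$ is bounded.

\subsection{An identity for two Green functions}

Define
\[
\ell(s)=\frac1\pi\ln\coth(\pi|s|),\qquad\Lambda(a)=\int_{-a}^a\ell(s)\,ds .
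\]
The function $\ell$ is even, positive, integrable, and decreasing on $(0,\infty)$. Thus $\Lambda$ is bounded and concave on $[0,\infty)$. Since $\coth(\pi s)\le1+\frac1{\pi s}\le\frac1s$ for $0<s\le1/e$, we have
\begin{equation}\label{osgood}
\Lambda(a)\le2a\ln(1/a)\qquad\text{for }0<a\le1/e .
\end{equation}

\begin{lemma}\label{key}
There is an absolute constant $C$ such that, for all distinct $x,y\in\hO$,
\[
\int_\OM|\na^\perp G_y\cdot\na G_x|=\Lambda\big(G(x,y)\big),\qquad
\int_\OM\frac{|\na^\perp G_y\cdot\na G_x|}{G_x}\le C .
\]
\end{lemma}

\begin{proof}
Let $a=G(x,y)$, and choose $\Tc$ with $\Tc(x)=0$ and $\Tc(y)=e^{-2\pi a}$. Introduce coordinates $s>0$, $\theta\in\R/\mathbb Z$ by $\Tc(z)=e^{2\pi(-s+i\theta)}$. Then \eqref{green} reads
\[
G_x=s,\qquad G_y=\frac1{4\pi}\ln\frac{\cosh2\pi(s+a)-\cos2\pi\theta}{\cosh2\pi(s-a)-\cos2\pi\theta}.
\]
Since $\na^\perp G_y\cdot\na G_x$ is a Jacobian determinant, $|\na^\perp G_y\cdot\na G_x|\,dz=|\pd_\theta G_y|\,ds\,d\theta$. For fixed $s\ne a$, $G_y$ is an increasing function of $\cos2\pi\theta$, so
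\[
\int_0^1|\pd_\theta G_y|\,d\theta=2\big(G_y|_{\theta=0}-G_y|_{\theta=1/2}\big)=\ell(s-a)-\ell(s+a).
\]
Integrating over $s>0$ gives $\int_{-a}^\infty\ell-\int_a^\infty\ell=\Lambda(a)$. Next, $t^{-1}\tanh t$ decreases on $(0,\infty)$, so
\[
\int_0^\infty\big(\ell(s-a)-\ell(s+a)\big)\frac{ds}s\le\frac1\pi\int_0^\infty\ln\frac{s+a}{|s-a|}\,\frac{ds}s .
\]
The last integral is finite and, by scaling, independent of $a$.
\end{proof}

\subsection{Biot--Savart law}

Let $v$ be admissible. In the bounded case we set $\beta=0$. In the exterior case we set
\begin{equation}\label{beta}
\beta=-\lim_{r\to\infty}\oint_{|x|=r}v\cdot\hat\tau\,ds=\lim_{R\to\infty}\int_\OM v\cdot\na^\perp\chi_R .
\end{equation}
The first limit exists by Stokes' formula, because $\curl v\in L^1$, and the second equality is seen in polar coordinates. The following form of the Biot--Savart law is checked in Subsection \ref{sect:BS}.

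\begin{proposition}\label{biot}
If $v$ is admissible, then $v=-\na^\perp G[\curl v+\beta\delta_\infty]$.
\end{proposition}

From now on, $u$ is a global weak solution and $T>0$ is fixed. Constants may depend on $\OM$, $u$ and $T$. For almost every $t$,
\[
u=-\na^\perp\psi,\qquad\psi(t,\cdot)=G[\mu_t],\qquad\mu_t=\om(t,\cdot)+\beta(t)\delta_\infty .
\]
We define $\beta_0$ and $\mu_0$ from $u_0$ in the same way. In the exterior case $\beta_0=-\gamma_0-\int\om_0$. Thus \emph{the sign hypothesis of both theorems says that $\mu_0\ge0$}.

The function $\beta$ is bounded on $[0,T]$, because $u$ and $\na G[\om]$ are bounded in $L^2$ of a ball contained in $\OM$. Hence $\mu_t$ has bounded total variation, and \eqref{koebe} gives
\begin{equation}\label{ubound}
|u(t,x)|\le C\big(1+1/d(x)\big).
\end{equation}
Integrating Lemma \ref{key} in $y$ against $|\mu_t|$ (the point $y=x$ contributes nothing), we get for every $x\in\hO$
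\begin{gather}
\int_\OM|u\cdot\na G_x|\le\int_{\hO}\Lambda\big(G(x,y)\big)\,d|\mu_t|(y)\le C,\label{flux1}\\
\int_\OM|u\cdot\na\ln G_x|\le C.\label{flux2}
\end{gather}

\subsection{Properties of weak solutions}

Taking $\f=\na^\perp f$ in \eqref{weak} shows that $\om$ solves \eqref{transport} with datum $\om_0$, for test functions $f\in C_c^\infty([0,\infty)\times\OM)$. We use the following standard consequence of the commutator lemma \cite[Lemma II.1]{DL}. \emph{If $u\in L^1_{\rm loc}([0,\infty);W^{1,1}_{\rm loc}(\OM))$ is divergence free and $\om$ is a bounded solution of \eqref{transport} in this sense, then so is $b(\om)$, with datum $b(\om_0)$, for every $b\in C^1(\R)$.} By uniform approximation, $b$ may be any continuous function.

This statement concerns only the interior of $\OM$. The boundary is handled by \eqref{flux2}.

\begin{proposition}\label{test}
Let $(\rho,\rho_0)$ be $(\om,\om_0)$ or $(|\om|,|\om_0|)$. Let $\Phi$ be bounded and locally Lipschitz on $[0,T]\times\OM$, with $\rho\,(\pd_t\Phi+u\cdot\na\Phi)$ integrable. Then, for almost every $t\le T$,
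\begin{equation}\label{balance}
\int_\OM\rho(t)\Phi(t)-\int_\OM\rho_0\Phi(0)=\int_0^t\!\!\int_\OM\rho\,(\pd_t\Phi+u\cdot\na\Phi).
\end{equation}
Moreover $\beta(t)=\beta_0$ for almost every $t$.
\end{proposition}

\begin{proof}
By mollification, \eqref{balance} holds if $\Phi$ has compact support in $[0,T]\times\OM$. Let $x_0$ be any point of $\OM$ in the bounded case, and $x_0=\infty$ in the exterior case. The functions $\eta_n=\chi(\frac1n\ln G_{x_0})$ belong to $C_c^\infty(\OM)$ and tend to $1$ almost everywhere, and $\|u\cdot\na\eta_n\|_{L^1(\OM)}\le C/n$ by \eqref{flux2}. It remains to write \eqref{balance} for $\eta_n\Phi$ and let $n\to\infty$.

In the exterior case, $\na^\perp\chi_R$ is a divergence free test field for large $R$, and \eqref{weak} gives
\[
\Big|\int_\OM(u(t)-u_0)\cdot\na^\perp\chi_R\Big|\le C\int_0^T\sup_{|x|\ge R}|u(s,x)|^2\,ds .
\]
The right side tends to $0$ as $R\to\infty$, by \eqref{ubound} and dominated convergence. So $\beta(t)=\beta_0$ by \eqref{beta}.
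\end{proof}

The choice $\Phi=1$ shows that $\int\om$ and $\int|\om|$ are conserved. Consequently, if $\mu_0\ge0$, then
\begin{equation}\label{positive}
\mu_t\ge0\quad\text{and}\quad\mu_t(\hO)=m:=\mu_0(\hO)\qquad\text{for almost every }t .
\end{equation}

\section{Liapounov estimate}\label{sect:liap}

\begin{lemma}\label{dtpsi}
After modification on a null set of times, $\psi$ is locally Lipschitz on $[0,T]\times\OM$, with $\psi(0,\cdot)=G[\mu_0]$, and almost everywhere
\[
\pd_t\psi(t,x)=\int_\OM\om(t,z)\,u(t,z)\cdot\na G_x(z)\,dz .
\]
\end{lemma}

\begin{proof}
Call the right side $Q(t,x)$. It is bounded by \eqref{flux1}. For $f\in C_c^\infty(\OM)$, the same bound allows us to take $\Phi=G[f]$ in \eqref{balance} and to use Fubini's theorem. As $\beta$ is constant,
\[
\int_\OM f\,\big(\psi(t)-G[\mu_0]\big)=\int_\OM G[f]\,(\om(t)-\om_0)=\int_0^t\!\!\int_\OM\om\,u\cdot\na G[f]=\int_0^t\!\!\int_\OM fQ .
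\]
Thus $\psi=G[\mu_0]+\int_0^tQ$ almost everywhere. Finally, $\na\psi$ is locally bounded by \eqref{ubound}.
\end{proof}

\begin{proposition}\label{liap}
Assume that $\mu_0\ge0$ and $m>0$. Let $M=\|\om\|_{L^\infty(\R^+\times\OM)}$ and $L=-\ln(\psi/m)$. Then, almost everywhere,
\begin{equation}\label{jensen}
|\pd_t\psi|\le Mm\,\Lambda(\psi/m).
\end{equation}
In particular $|\pd_tL+u\cdot\na L|\le2ML$ almost everywhere on $\{L\ge1\}$.
\end{proposition}

\begin{proof}
By \eqref{positive}, $\mu_t/m$ is a probability measure. Lemma \ref{dtpsi}, \eqref{flux1} and the concavity of $\Lambda$ give
\[
|\pd_t\psi(t,x)|\le M\int_{\hO}\Lambda\big(G(x,y)\big)\,d\mu_t(y)\le Mm\,\Lambda\Big(\frac1m\int_{\hO}G(x,y)\,d\mu_t(y)\Big),
\]
which is \eqref{jensen}. The last assertion follows from \eqref{osgood} and $u\cdot\na\psi=0$.
\end{proof}

\section{Vorticity away from the boundary}\label{sect:support}

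\begin{proposition}\label{support}
If $\mu_0\ge0$ and $\om_0$ is compactly supported in $\OM$, then there is a compact set $K\subset\OM$ which contains $\supp\om(t)$ for almost every $t\le T$.
\end{proposition}

\begin{proof}
If $m=0$, then $\om=0$ by \eqref{positive}. Assume $m>0$, so that $\psi(0,\cdot)$ is continuous and positive. Choose $A\ge1$ with $L(0,\cdot)\le A$ on $\supp\om_0$, and set
\[
\Phi=F\big(e^{-2Mt}L-A\big),\qquad F(s)=\min(1,\max(s,0)).
\]
This function equals $1$ where $\psi$ is small, and it is locally Lipschitz. Its derivatives vanish almost everywhere outside $\{1\le L\le(A+1)e^{2MT}\}$. By Proposition \ref{liap}, $\pd_t\Phi+u\cdot\na\Phi$ is therefore bounded and non-positive. Since $\om_0\Phi(0)=0$, \eqref{balance} gives $\int|\om(t)|\Phi(t)\le0$. Hence
\[
\psi(t,\cdot)\ge m\exp(-Ae^{2Mt})\quad\text{on }\supp\om(t).
\]
By Lemma \ref{basic}, $\psi(t,x)=G[\om(t)+\beta_0\delta_\infty](x)$ tends to $0$ as $d(x)\to0$, uniformly in $t$. So the supports stay at a fixed positive distance from $\pd\OM$.

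It remains to bound them in the exterior case. Take $R$ with $\Cc\cup\supp\om_0\subset B(0,R)$. By \eqref{ubound}, $|u|\le V$ on $\{|x|\ge R\}$ for some constant $V$. The same argument with $\Phi=F(|x|-R-Vt)$ shows that $|x|\le R+Vt$ on $\supp\om(t)$.
\end{proof}

\section{Uniqueness of weak solutions}\label{sect:unique}

We now prove uniqueness in Theorems \ref{main1} and \ref{main2}. Let $u_1,u_2$ be two global weak solutions with datum $u_0$, and write $\tilde u=u_1-u_2$, $\tilde\om=\om_1-\om_2$, $\tilde\psi=\psi_1-\psi_2$. On $[0,T]$ both vorticities are supported in a compact set $K\subset\OM$. Both solutions have the same $\beta$, so $\tilde\psi=G[\tilde\om]$. Then $\tilde\psi\circ\Tc^{-1}$ is the Green potential in the disk of a bounded, compactly supported function, and Green's formula in the disk gives
\[
E(t):=\int_\OM|\tilde u|^2=\int_\OM|\na\tilde\psi|^2=\int_\OM\tilde\om\,\tilde\psi\le C .
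\]

Apply \eqref{balance} with $\Phi=\tilde\psi$ to each solution and subtract. With $J=\om_1u_1-\om_2u_2$, we get
\[
E(t)=\int_0^t\!\!\int_\OM\big(\tilde\om\,\pd_t\tilde\psi+J\cdot\na\tilde\psi\big)
=2\int_0^t\!\!\int_\OM J\cdot\na\tilde\psi
=2\int_0^t\!\!\int_\OM\tilde\om\,u_1\cdot\na\tilde\psi .
\]
The second equality follows from $\pd_t\tilde\psi(x)=\int J\cdot\na G_x$ and Fubini's theorem. The third follows from $J=\tilde\om u_1+\om_2\tilde u$ and $\tilde u\cdot\na\tilde\psi=0$.

The last integrand vanishes outside $K$. We may therefore replace $u_1$ by $w=\zeta u_1$, where $\zeta\in C_c^\infty(\OM)$ equals $1$ on $K$, and integrate by parts with no boundary term:
\[
\int_\OM\tilde\om\,w\cdot\na\tilde\psi=-\int_\OM\Delta\tilde\psi\;w\cdot\na\tilde\psi
=\int_\OM\Big(\sum_{i,j}\pd_iw_j\,\pd_i\tilde\psi\,\pd_j\tilde\psi-\frac12|\na\tilde\psi|^2\diver w\Big).
\]
By \eqref{ubound}, $\diver w$ and $\curl w$ are bounded, and $\tilde u$ is bounded on $\supp\zeta$. The Calder\'on--Zygmund inequality in $\R^2$ gives
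\[
\|\na w\|_{L^p}\le Cp\big(\|\diver w\|_{L^p}+\|\curl w\|_{L^p}\big)\le Cp,\qquad2\le p<\infty .
\]
By H\"older's inequality,
\[
E(t)\le C\int_0^t\|\na w\|_{L^p}\|\tilde u\|_{L^\infty(\supp\zeta)}^{2/p}E^{1-1/p}\,ds\le C_1p\int_0^tE^{1-1/p}\,ds
\]
for almost every $t\le T$, with $C_1$ independent of $p$. Integrating this inequality yields $E(t)\le(C_1t)^p$. Letting $p\to\infty$, we find $E=0$ for almost every $t<\min(T,1/C_1)$. Finitely many repetitions, with the same $C_1$, cover $[0,T]$. As $T$ is arbitrary, $u_1=u_2$. \qed

\section{Two classical facts}\label{sect:tech}

We write both proofs for exterior domains. In the bounded case, $\chi_R=1$ on $\OM$ for large $R$ and the terms at infinity disappear.

\subsection{Proof of Proposition \ref{biot}}\label{sect:BS}

Let $\om=\curl v$ and $\mu=\om+\beta\delta_\infty$. Take $\f\in C_c^\infty(\OM;\R^2)$ and put $f=G[\curl\f]$. Near infinity $f$ is bounded and harmonic, so $f=f(\infty)+O(|x|^{-1})$ and $\na f=O(|x|^{-2})$. The field $\f+\na^\perp f$ is curl free and has no circulation at infinity. It is thus a gradient $\na q$, with $q=O(|x|^{-1})$. By reflection, $f\circ\Tc^{-1}$ extends smoothly across the unit circle, on which it vanishes. Hence, near $\pd\OM$,
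\begin{equation}\label{near}
|f|\le C(1-|\Tc|),\qquad|\na q|=|\na f|\le C|\Tc'| .
\end{equation}
Note that $\int_\OM|\Tc'|^2=\pi$. For large $R$,
\[
\f=\na(\chi_Rq)-\na^\perp(\chi_Rf)-q\na\chi_R+f\na^\perp\chi_R .
\]
We integrate this against $v$. The first term gives $0$ by \eqref{tangent}. The second gives $\int\om\chi_Rf$. To see this, multiply $\chi_Rf$ by $1-\chi(n(1-|\Tc|))$, integrate by parts and let $n\to\infty$; dominated convergence applies by \eqref{near}, since $|v||\Tc'|$ is integrable near $\pd\OM$. As $R\to\infty$, the decay of $v$ and \eqref{beta} show that the last two terms contribute $0$ and $\beta f(\infty)$. Therefore, by the symmetry of $G$,
\[
\int_\OM v\cdot\f=\int_{\hO}f\,d\mu=\int_\OM G[\mu]\curl\f=-\int_\OM\na^\perp G[\mu]\cdot\f .
\]
This proves the proposition. \qed

\subsection{Existence}

Existence is proved in \cite{GL1,GL2} without any sign condition. When $\mu_0\ge0$, the usual time discretization gives it quickly, together with the decay at infinity that our definition requires. We may assume $\mu_0\ne0$.

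Given $h>0$, define $\om^h$ from $\om^h(0)=\om_0$ as follows. On $[kh,(k+1)h]$, transport $\om^h(kh)$ by the stationary field $u^h=-\na^\perp\psi^k$, where $\psi^k=G[\om^h(kh)+\beta_0\delta_\infty]$. This field is divergence free, locally log-Lipschitz, and satisfies \eqref{ubound}. Its trajectories lie on level sets of $\psi^k$, which is positive and tends to $0$ at $\pd\OM$. They therefore form a complete, area preserving flow of $\OM$. It follows that $\om^h\ge0$ has the same $L^1$ and $L^\infty$ norms as $\om_0$. So \eqref{ubound} holds uniformly in $h$ and $t$, and $\supp\om^h(t)\subset B(0,R+Vt)$ for some fixed $R$ and $V$.

Since $\pd_t\om^h=-\diver(u^h\om^h)$, Ascoli's theorem gives a sequence $h\to0$ along which $\om^h(t)\to\om(t)$ weakly-$*$ in $L^\infty$, locally uniformly in $t$. Put $\mu_t=\om(t)+\beta_0\delta_\infty$, $\psi=G[\mu_t]$ and $u=-\na^\perp\psi$. By \eqref{koebe}, $u^h\to u$ pointwise and locally boundedly, so $\om$ solves \eqref{transport} with datum $\om_0$. Also $u(0)=u_0$ by Proposition \ref{biot}.

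As $\R^2\setminus\OM$ is connected, every test field in \eqref{weak} has the form $\na^\perp f$, where $f$ vanishes near $\pd\OM$ and is independent of $x$ near infinity. For such $f$,
\[
\int_\OM u\cdot\na^\perp f=-\int_{\hO}f\,d\mu_t,\qquad\int_\OM(u\otimes u):\na\na^\perp f=-\int_\OM\om\,u\cdot\na f .
\]
Thus \eqref{weak} follows from \eqref{transport}, because $\om$ has bounded support and $\beta_0$ is constant.

It remains to check that $u$ is admissible. It decays at infinity by \eqref{koebe}. For $\e>0$, the function $\psi_\e=\max(\psi-\e,0)$ vanishes near $\pd\OM$, so $\na^\perp\psi_\e$ satisfies \eqref{tangent}. Testing $-\Delta\psi=\om$ with $\chi_R^2\psi_\e$ and using \eqref{log}, we bound $\|\chi_R\na\psi_\e\|_{L^2}$ uniformly in $\e$ and $t$. Letting $\e\to0$ shows that $u$ is bounded in $L^2_{\rm loc}(\overline\OM)$ and satisfies \eqref{tangent}. This completes the proof of Theorems \ref{main1} and \ref{main2}. \qed

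\section{Final remarks}\label{sect:final}

\subsection{The class of solutions}\label{sect:class}

The uniqueness theorems of \cite{L} are printed with $L^2_{\rm loc}(\OM)$ in place of $L^2_{\rm loc}(\overline\OM)$, and with \eqref{tangent} integrated in time. Our proof covers that reading too. Square integrability up to the boundary served only to make $|v||\Tc'|$ integrable near $\pd\OM$ in Subsection \ref{sect:BS}. This already follows from the existence of the integrals in \eqref{tangent} for $q=\chi_R\operatorname{Re}\Tc$ and $q=\chi_R\operatorname{Im}\Tc$. Moreover, countably many $\f$ and $R$ suffice in that subsection, so the time-integrated condition gives Proposition \ref{biot} at almost every time.

The decay of $u(t)$ at infinity is not repeated in the statement of \cite[Theorem 1.3]{L}, but it is part of the Biot--Savart law used there. It cannot be omitted: outside the unit disk, $u=t\,\na(x_1+x_1/|x|^2)$ meets all the other requirements with $u_0=0$.

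\subsection{Vorticity constant near the boundary}

The compact support of $\om_0$ played no role in the estimates of Sections \ref{sect:green} and \ref{sect:liap}. As in \cite{L,HZ2}, Theorem \ref{main1} extends to bounded $\om_0\ge0$ equal to a constant $c$ near $\pd\OM$. Indeed, Proposition \ref{test} holds with the same proof for $\rho=|\om-c|$, and Section \ref{sect:support} then confines $\supp(\om-c)$. In Section \ref{sect:unique}, $\tilde\om$ is still compactly supported, and \eqref{flux1} justifies the use of \eqref{balance} and of Fubini's theorem.

\subsection{Trajectories}

Han and Zlato\v s ask whether, on some planar domain, a particle trajectory of a solution with $\om\ge0$ can reach the boundary in finite time \cite[Remark 2 after Theorem 1.1]{HZ2}. For bounded simply connected domains the answer is no. Let $m>0$, let $X$ be a trajectory, and put $a(t)=\psi(t,X(t))/m$. By continuity, the time-integrated form of \eqref{jensen} holds at every point of $\OM$. For almost every $t$ we also have $\psi(t,X(t+h))-\psi(t,X(t))=o(h)$, because $u\cdot\na\psi=0$. Hence $|a'|\le M\Lambda(a)$ almost everywhere. By \eqref{osgood}, $a(t)\ge\exp(-Ae^{2Mt})$ for some $A$, and Lemma \ref{basic} keeps $X$ away from $\pd\OM$ on bounded time intervals.

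\end{document}
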